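\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb{C}} \nc{\bQ}{\mathbb{Q}} \nc{\bZ}{\mathbb{Z}}
\nc{\bP}{\mathbb{P}} \nc{\bK}{\mathbb{K}}
\nc{\cO}{\mathcal{O}} \nc{\cL}{\mathcal{L}} \nc{\cH}{\mathcal{H}}
\nc{\cT}{\mathcal{T}} \nc{\cD}{\mathcal{D}} \nc{\cV}{\mathcal{V}}
\nc{\cE}{\mathcal{E}} \nc{\cM}{\mathcal{M}} \nc{\sH}{\mathsf{H}}
\nc{\fg}{\mathfrak{g}} \nc{\fb}{\mathfrak{b}} \nc{\fn}{\mathfrak{n}}
\nc{\ft}{\mathfrak{t}} \nc{\fh}{\mathfrak{h}} \nc{\fl}{\mathfrak{l}}
\nc{\fp}{\mathfrak{p}} \nc{\fq}{\mathfrak{q}} \nc{\fz}{\mathfrak{z}}
\nc{\fw}{\mathfrak{w}} \nc{\fu}{\mathfrak{u}} \nc{\fm}{\mathfrak{m}}
\nc{\Ad}{\mathrm{Ad}} \nc{\ad}{\mathrm{ad}} \nc{\Irr}{\mathrm{Irr}}
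\nc{\Res}{\mathrm{Res}} \nc{\Spec}{\mathrm{Spec}\,} \nc{\wt}{\mathrm{wt}}
\nc{\rk}{\mathrm{rk}\,} \nc{\td}{\mathrm{d}} \nc{\crho}{\check{\rho}}
\nc{\hot}{\,\widehat{\otimes}\,}
\nc{\lp}[1]{(\!(#1)\!)} \nc{\ps}[1]{[\![#1]\!]}

\begin{document}

\begin{abstract}
An irreducible meromorphic $G$-connection $\sigma$ on a curve $X$ can be written as an oper, at the cost of apparent singularities. We show that $\frac12\dim H^1(X,j_{!*}\ad\,\sigma)$ apparent singularities suffice, for every semisimple group, every genus and arbitrary irregular singularities. The bound is optimal for every collection of formal types that occurs. In particular, an irreducible cohomologically rigid connection is an oper on its whole domain, which extends Oshima's solution of a problem of Katz to all groups and to irregular connections. We also show that every meromorphic $G$-connection, reducible or not, has a generically non-degenerate oper structure, answering a question of Arinkin.
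\end{abstract}

\title{The Minimal Number of Apparent Singularities of a $G$-Connection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}
Passing from a first order system to a single differential equation usually creates new singular points, called \emph{apparent singularities}. A count of constants going back to Poincar\'e shows that they cannot be avoided in general, and it is an old problem to decide how many are needed. For a reductive group, the role of a single equation is played by an \emph{oper} \cite{BD}. Opers are also the input of the Beilinson--Drinfeld construction of Hecke eigensheaves, so the same problem arises in the geometric Langlands program.

This article gives the optimal bound for irreducible connections, with no restriction on the group, the genus or the formal types. We start by recalling what is known.

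\subsection{Opers and apparent singularities}
\subsubsection{}
Let $S\subset\bP^1$ be finite. Ohtsuki \cite{Oh} proved that an irreducible local system of rank $n$ on $\bP^1-S$, with one semisimple local monodromy, comes from a Fuchsian equation with at most
\begin{equation}\label{eq:Ohtsuki}
\tfrac12 n(n-1)(|S|-2)-n+1
\end{equation}
apparent singularities. He also treated higher genus. The number \eqref{eq:Ohtsuki} is half the dimension of the moduli space for generic local monodromies, and the apparent singularities form half of a system of Darboux coordinates there \cite{DM}. For irregular systems an estimate was given by Gontsov and Vyugin \cite{GV}. These bounds do not take degenerations of the local monodromies into account.

\subsubsection{}
At the other extreme, Katz \cite{Ka} asked whether an irreducible \emph{rigid} local system comes from an equation with no apparent singularity at all. Oshima \cite{Os} proved this for Fuchsian equations. His proof uses middle convolution, which is not available for a general group.

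\subsubsection{}
For a reductive group $G$, Frenkel and Zhu \cite{FZ} showed that every connection on the punctured formal disk has an oper structure. Arinkin \cite{Ar} showed that an irreducible connection on a curve has one over some dense open subset. His theorem does not bound the number of points removed. Oper structures without apparent singularities are known for particular rigid connections. The Frenkel--Gross connection \cite{FGr} is an oper by construction. For a large class of $\theta$-connections, Chen and Yi \cite{CY} obtained such a structure along with the geometric Langlands correspondence for them.

\subsection{The optimal bound}
Let $X$ be a smooth connected projective complex curve, $S\subset X$ a nonempty finite set, and $j:U=X-S\to X$ the inclusion. Oper structures depend only on the induced connection for the adjoint group, so we take $G$ semisimple of adjoint type. For an irreducible $G$-connection $\sigma$ on $U$ put
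\[
\kappa(\sigma)=\tfrac12\dim H^1(X,j_{!*}\ad\,\sigma).
\]
This integer depends only on the genus and on the \emph{formal types} of $\sigma$, i.e.\ the isomorphism classes of its restrictions to the punctured formal disks at $S$.

\begin{thm}[Theorem \ref{t:main}]\label{t:intro}
Let $\sigma$ be an irreducible $G$-connection on $U$.
\begin{itemize}
\item[(i)] It has an oper structure with at most $\kappa(\sigma)$ apparent singularities in $U$.
\item[(ii)] There is an irreducible connection on $U$ with the same formal types, all of whose oper structures have at least $\kappa(\sigma)$ distinct apparent singularities in $U$.
\end{itemize}
\end{thm}

\begin{rem}\mbox{}
\begin{itemize}
\item[(i)] The formal types are arbitrary. They may be irregular, ramified or resonant, and the formal monodromy need not be semisimple.
\item[(ii)] For regular singular connections of rank $n$ on $\bP^1$, the number $\kappa$ is at most \eqref{eq:Ohtsuki}, with equality only if all local monodromies are regular elements. The case $\kappa=0$ recovers Oshima's answer to the question of Katz.
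\item[(iii)] As in the classical problem, the exponents of the oper at $S$ are not prescribed.
\end{itemize}
\end{rem}

\subsection{Idea of proof}
We take two ideas from \cite{CY}. The first is to begin with a space of global opers cut out by local conditions, and only afterwards to identify the underlying connections with the given one. The second is to use a Kostant section adapted to a grading, rescaled by the cocharacter of the principal $\mathfrak{sl}_2$, as in \cite[Appendix A]{CY}.

In \cite{CY} there are no apparent singularities, and the identification uses Hecke eigensheaves and physical rigidity. Here we let $\ell$ apparent singularities move, and we use a count of equations instead. Iterating the rescaling, we count the equations needed to fix an arbitrary formal type. This leaves a family of opers of dimension at least $\ell+\kappa$. Fixing the global connection takes $2\kappa$ further equations. So if $\ell>\kappa$, an oper structure on $\sigma$ moves in a curve. When that curve is completed, an apparent singularity must fall into $S$, because $U$ is affine. This produces a smaller oper structure, and (i) follows by descent. For (ii), we show that deformations of an oper which fix the formal types and the apparent singularities are isotropic. For related symplectic geometry in type $A$, see \cite{DM,DDX}.

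\subsection{Applications}
Theorem \ref{t:intro} shows that every irreducible cohomologically rigid connection is an oper on all of $U$ (Corollary \ref{c:rigid}). It also gives bounds for scalar equations and for connections on complete curves (Corollaries \ref{c:scalar} and \ref{c:complete}).

The method gives a result on reducible connections as well. Arinkin \cite[\S1.2]{Ar} left open whether they always have generically non-degenerate oper structures; see also the introduction of \cite{FZ}. Beraldo, Kazhdan and Schlank \cite{BKS} proved this for semisimple local systems and classical groups. We prove it in general in Theorem \ref{t:reducible}.

\subsection{Future directions}
Our proof does not control the exponents at $S$ of the final oper. For rigid connections it would be useful to know which exponents occur, since they determine the central characters in the Beilinson--Drinfeld construction. We also do not determine the optimal number of apparent singularities for reducible connections.

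\subsection{Organization of the article}
In \S\ref{s:setup} we fix notation and state the main theorem precisely. In \S\ref{s:local} and \S\ref{s:global} we count the equations that make a deformation of a connection trivial, first locally and then globally. In \S\ref{s:opers} we apply these counts to a space of global opers. The main theorem is proved in \S\ref{s:proof}, and \S\ref{s:applications} contains the applications.

\section{Set up}\label{s:setup}
Let $G$ be a connected semisimple adjoint group of rank $r$, with Borel subgroup $B=TN$, opposite Borel subgroup $B^-=TN^-$, simple roots $\alpha_i$ and Killing form $(\ ,\ )$. Choose nonzero $f_i\in\fg_{-\alpha_i}$, put $f=\sum f_i$, and let $\{e,2\crho,f\}$ be the principal triple. Put $\fg^{(-1)}=\fb\oplus\bigoplus\bC f_i$. Let $g_X$ be the genus of $X$ and $\Omega$ its canonical bundle. For $s\in S$ fix a rational function $t_s$ that is a coordinate at $s$.

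A \emph{test ring} is a complete Noetherian local $\bC$-algebra $(R,\fm)$ with residue field $\bC$. Its quotients are taken by proper ideals. For a vector space $W$ we write $W\hot\fm=\varprojlim W\otimes\fm/\fm^i$. We will use the following two facts.
\begin{itemize}
\item[(F1)] A $G$-bundle on $X_R$ is trivial on $U_R$ \cite[Theorem 3]{DS}.
\item[(F2)] If an element of $\varprojlim\cO(U)\otimes R/\fm^i$ has pole orders along $S$ bounded independently of $i$, then it lies in $\cO(U)\otimes R$. The same holds for $1$-forms. Indeed, the spaces $H^0(X,\cO(nS))$ and $H^0(X,\Omega(nS))$ have finite dimension.
\end{itemize}

\subsection{Connections}
By (F1), a $G$-connection on $U$ has the form $\sigma=\td+A$ with $A\in\fg\otimes\Omega(U)$. We write $g\cdot A=\Ad_gA-\td g\,g^{-1}$ and $\nabla=\nabla_A=\td+\ad A$. Then
\begin{equation}\label{eq:exp}
\exp(\xi)\cdot A=A-\frac{\exp(\ad\,\xi)-1}{\ad\,\xi}\,\nabla\xi .
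\end{equation}
We call $\sigma$ \emph{irreducible} if it has no horizontal reduction to a proper parabolic subgroup. This property is unchanged by shrinking $U$. The centralizer of a nonzero element of $\fg$ lies in a proper parabolic subgroup. So for irreducible $\sigma$, the connection $\ad\,\sigma$ has no nonzero horizontal section, and $\mathrm{Aut}(\sigma)$ is finite.

Put
\[
\bK=\bigoplus_{s\in S}\fg\lp{t_s},\qquad \bK_U=\fg\otimes\cO(U),\qquad
Q=\Big(\bigoplus_{s\in S}\fg\lp{t_s}\td t_s\Big)\Big/\fg\otimes\Omega(U).
\]
A collection of local forms is \emph{global} if its class in $Q$ is zero. Let $\bK^\nabla\subset\bK$ be the finite-dimensional space of horizontal elements, and put
\[
\sH=\{w\in\bK\mid\nabla w\text{ is global}\}/(\bK_U+\bK^\nabla).
\]
The map $w\mapsto\nabla w$ identifies $\sH$ with the space of classes in $H^1_{\mathrm{dR}}(U,\ad\,\sigma)$ that vanish on the punctured formal disks. This is the finite-dimensional space $H^1(X,j_{!*}\ad\,\sigma)$, cf.\ \cite{FGr}. By Serre duality, the kernel of $\nabla:\bK/\bK_U\to Q$ is dual to $H^1_{\mathrm{dR}}(U,\ad\,\sigma)$. It follows that
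\begin{equation}\label{eq:pairing}
\langle w,w'\rangle=\sum_s\Res_s(w,\nabla w')
\end{equation}
is a symplectic form on $\sH$.

For a $G$-connection on a punctured formal disk, let $h^0$ be the dimension of the space of horizontal sections of the adjoint connection, and $\Irr$ the irregularity of the adjoint connection. Put $\delta=\dim\fg-h^0+\Irr$, and let $\delta_s$ be this number for $\sigma$ at $s$. For irreducible $\sigma$, the Euler characteristic formula \cite[II.6.21]{De} gives
\begin{equation}\label{eq:kappa}
\kappa(\sigma)=\tfrac12\dim\sH=(g_X-1)\dim G+\tfrac12\sum_{s\in S}\delta_s .
\end{equation}

\subsection{Oper structures}\label{ss:opers}
A $B$-reduction of the trivial bundle is a morphism $\beta:U\to G/B$. It gives a line bundle $\cL_\lambda$ for each character $\lambda$ of $B$. Its failure to be horizontal is a section of $(\fg/\fb)_\beta\otimes\Omega$. We call $\beta$ \emph{transversal} if this section lies in $(\fg^{(-1)}/\fb)_\beta\otimes\Omega$. The section then has components $\phi_i\in\Gamma(U,\cL_{-\alpha_i}\otimes\Omega)$.

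An \emph{oper structure} is a transversal reduction such that no $\phi_i$ is identically zero. If $\phi_i=0$, the induced reduction to the $i$-th maximal parabolic subgroup is horizontal. So every transversal reduction of an irreducible connection is an oper structure.

\begin{thm}[{\cite[Theorem A]{Ar}}]\label{t:Arinkin}
Every $G$-connection on $U$ has a transversal reduction.
\end{thm}

For an oper structure $\beta$, let $D_i\subset U$ be the divisor of $\phi_i$. The \emph{apparent singularities} of $\beta$ are the points of $\bigcup_i D_i$. Away from them, $(\sigma,\beta)$ is an oper in the sense of \cite{BD}. Write the sum of the positive roots as $2\rho=\sum n_i\alpha_i$, and put
\[
\ell(\beta)=\sum_i\deg D_i,\qquad \wt(\beta)=\sum_i n_i\deg D_i .
\]
The number of apparent singularities is at most $\ell(\beta)$.

We recall the Drinfeld--Sokolov lemma \cite[Lemma 4.2.2]{Fr}. Let $\mathcal A$ be a commutative $\bC$-algebra with a derivation $\partial$. Every operator in $\partial+f+\fb\otimes\mathcal A$ is carried into $\partial+f+\fg^e\otimes\mathcal A$ by a unique element of $N(\mathcal A)$. Hence, on an open set with an \'etale coordinate $z$ and no apparent singularity, the $B$-bundle has a unique trivialization in which the connection is $\td+(f+v)\td z$ with $v$ valued in $\fg^e$. We call this the \emph{canonical form}. It exists in families, and it determines the oper up to isomorphism on that open set.

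\subsection{The main theorem}
\begin{thm}\label{t:main}
Let $\sigma$ be an irreducible $G$-connection on $U$.
\begin{itemize}
\item[(i)] Every oper structure $\beta$ on $\sigma$ that minimizes $\wt(\beta)$ satisfies $\ell(\beta)\le\kappa(\sigma)$.
\item[(ii)] There is an irreducible $G$-connection $\sigma'$ on $U$ with the same formal types as $\sigma$, such that every oper structure on $\sigma'$ has at least $\kappa(\sigma)$ distinct apparent singularities.
\end{itemize}
\end{thm}
A minimizer in (i) exists by Theorem \ref{t:Arinkin}.

\section{Local deformations with fixed formal type}\label{s:local}
The goal of this section is the following count.

\begin{prop}\label{p:local}
Let $n\ge1$, let $R$ be a test ring, and let $A_R\in t^{-n}\fg\otimes R\ps{t}\td t$ have reduction $A$ modulo $\fm$. Assume that the coefficient of $t^{-n}\td t$ in $A$ is a regular element of $\fg$. Then there are a quotient $R'$ of $R$ with
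\[
\dim R'\ge\dim R-\big(n\dim B-\tfrac12\delta(A)\big)
\]
and an element $g\in G(R'\lp{t})$ with $A_{R'}=g\cdot A$.
\end{prop}

The proof follows the steps of formal reduction theory \cite[\S9]{BV} and counts the equations used at each step. Twisted groups appear along the way, so we prove a graded version.

\subsection{The graded statement}
Let $H$ be a connected reductive group with an automorphism $\theta$ of finite order. For $j\in\bQ$, let $\fh_j$ be the eigenspace of $\theta$ on $\fh$ with eigenvalue $\exp(2\pi\sqrt{-1}j)$. We use the same notation for $\theta$-stable subspaces, which we call graded. Put
\[
L(R)=\Big\{\sum_{j\gg-\infty}x_jt^j\ \Big|\ x_j\in\fh_j\otimes R\Big\},\qquad L=L(\bC).
\]
Let $L_{\ge-k}(R)$ be the part with $j\ge-k$. Let $\cH(R)$ be the group of elements of $\bigcup_mH(R\lp{t^{1/m}})$ on which $\theta$ acts as the substitution $t^j\mapsto\exp(2\pi\sqrt{-1}j)t^j$.

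In the rest of this section, $A\in L(R)$ stands for the connection $\td+A\frac{\td t}{t}$, and $\cH(R)$ acts by gauge transformations. For $A\in L$, the operator $t\partial_t+\ad A$ makes $L$ a differential module over $\bC\lp{t}$. We denote its invariants by $h^0(A)$ and $\Irr(A)$.

\begin{prop}\label{p:graded}
Let $k\in\bQ_{\ge0}$, and let $A_R\in L_{\ge-k}(R)$ have reduction $A=\sum A_jt^j$. Assume that $A_{-k}$ is regular in $\fh$, with centralizer $\fz$. Define $c=c(A,k)$ by
\begin{equation}\label{eq:c}
2c=\sum_{-k\le j<0}\dim\fh_j+\sum_{0\le j\le k}\dim\fz_j+h^0(A)-\Irr(A).
\end{equation}
Then $A_{R'}\in\cH(R')\cdot A$ for some quotient $R'$ of $R$ with $\dim R'\ge\dim R-c$.
\end{prop}

For $H=G$, $\theta=1$ and $k=n-1$, we have $2c=n(\dim\fg+r)-\delta(A)$. So Proposition \ref{p:local} is a special case.

\begin{lem}\label{l:slice}
Let $k>0$ and $Y=A_{-k}$. Let $\fw$ be a graded subspace with $\fh=[Y,\fh]+\fw$. Then $A_R$ is gauge equivalent to an element $t^{-k}Y+\sum_{j\ge-k}w_jt^j$ with $w_j\in\fw_j\otimes R$ and $w_{-k}\equiv0$ modulo $\fm$.
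\end{lem}
\begin{proof}
The map $H^\theta\times\fw_{-k}\to\fh_{-k}$, $(g,w)\mapsto\Ad_g(Y+w)$, is smooth at $(1,0)$. So we may assume that the leading coefficient of $A_R$ is $Y_R=Y+w_{-k}$. By Nakayama's lemma, $\fh_{j-k}\otimes R=[Y_R,\fh_j\otimes R]+\fw_{j-k}\otimes R$. For $j>0$ and $\xi\in\fh_j\otimes R$, the gauge transformation $\exp(t^j\xi)$ adds $[\xi,Y_R]$ to the coefficient of $t^{j-k}$ and fixes the lower coefficients. We apply such transformations for increasing $j$. Their product converges $t$-adically.
\end{proof}

\subsection{The regular singular case}\label{ss:k=0}
We first prove Proposition \ref{p:graded} for $k=0$. The link with nilpotent orbits used here is familiar from the description of opers with regular singularities in \cite{FGa}.

Let $A_0=\lambda+\nu_0$ be the Jordan decomposition, and put $\fl=\ker(t\partial_t+\ad\,\lambda)\subset L$. Setting $t=1$ identifies $\fl$ with the Lie algebra of the reductive group $M=(H^\tau)^\circ$, where $\tau=\theta\circ\Ad\exp(2\pi\sqrt{-1}\lambda)$. The grading of $\fl$ by powers of $t$ is the grading by $-\ad\,\lambda$. So it comes from a rational cocharacter $\mu$ of $M$ such that $\lambda+\mu$ is central in $\fl$. Thus $\fp=\fl_{\ge0}$ is a parabolic subalgebra with Levi factor $\fl_0=\fh_0^\lambda$. The map $g\mapsto t^\mu gt^{-\mu}$ sends $M(R)$ into the stabilizer of the connection $\lambda$ in $\cH(R)$.

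Since $\fh_0=[A_0,\fh_0]+\fl_0$, we can conjugate the constant term $A_{R,0}$ into $\fl_0\otimes R$ without changing $A_0$. For $j>0$, the operator $j+\ad A_{R,0}$ then preserves each eigenspace of $\ad\,\lambda$ in $\fh_j\otimes R$. It is invertible there unless the eigenvalue is $-j$. So successive transformations $\exp(t^j\xi)$ bring $A_R$ to the form $\lambda+\nu_R$ with $\nu_R\in\fp\otimes R$. The reduction $\nu$ of $\nu_R$ has constant term $\nu_0$, so it is nilpotent. The operator $t\partial_t+\ad\,\lambda$ is semisimple in each degree and commutes with $\ad\,\nu$. Hence $h^0(A)=\dim\fl^\nu$.

The element $\nu_0$ is regular nilpotent in $\fh^\lambda$, so it lies in a unique Borel subalgebra of $\fh^\lambda$. Every Borel subalgebra of $\fl_0$ is the intersection of $\fl_0$ with one of $\fh^\lambda$. Hence $\nu_0$ is regular in $\fl_0$, and $\dim\fz_0=\rk\fl$. Therefore $2c=\rk\fl+\dim\fl^\nu$.

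Let $O$ be the $M$-orbit of $\nu$. Let $Z\subset O\cap\fp$ be the locus where the $\fl_0$-component is regular nilpotent. Then $Z$ is a homogeneous bundle over the flag variety of $\fl_0$. Its fiber is open in $O\cap\fu$, where $\fu$ is the nilradical of a Borel subalgebra of $\fl$. By Spaltenstein's theorem \cite{Sp}, \cite[Theorem 3.3.7]{CG}, the variety $O\cap\fu$ has pure dimension $\frac12\dim O$. So $Z$ has pure codimension
\[
\tfrac12(\dim\fl+\rk\fl)-\tfrac12\dim O=c
\]
in $\fp$. Let $\Spec R'$ be the preimage of $Z$ under $\nu_R:\Spec R\to\fp$. The ring $R'$ is a quotient of $R$. It is also the quotient of $R\hot\widehat{\cO}_{Z,\nu}$ by $\dim\fp$ elements, so $\dim R'\ge\dim R-c$. As $M\to O$ is smooth, $\nu_{R'}=\Ad_g\nu$ for some $g\in M(R')$. This proves the case $k=0$.

\subsection{The irregular case}
Now let $k>0$. We use induction on $\dim H$.

\subsubsection{The center}
Suppose $H$ is a torus. We impose $A_{R,j}=A_j$ for $-k\le j\le0$, and remove the terms with $j>0$ by exponentiating a primitive. Since $\theta$ preserves the cocharacter lattice, $\dim\fh_j=\dim\fh_{-j}$. Also $h^0=\dim\fh_0$ and $\Irr=0$. So we have imposed exactly $c$ equations.

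In general, $c$ is additive for the decomposition of $\fh$ into its center and its derived algebra, and the two components of $A_R$ can be treated one after the other. So we may assume that $H$ is semisimple and nontrivial.

\subsubsection{Non-nilpotent leading term}\label{sss:Levi}
Suppose the semisimple part $\Gamma\in\fh_{-k}$ of $A_{-k}$ is nonzero. Its centralizer $H^\Gamma$ is a proper $\theta$-stable Levi subgroup. We have $\fh=\fh^\Gamma\oplus\fq$ with $\fq=[\Gamma,\fh]$, and $\ad A_{-k}$ is invertible on $\fq$. By Lemma \ref{l:slice} we may assume that $A_R$ has coefficients in $\fh^\Gamma$. The element $A_{-k}$ is regular in $\fh^\Gamma$, with the same centralizer $\fz$.

The $\fq$-part of $L$ is a direct summand of pure slope $k$. It contributes $0$ to $h^0$ and $k\dim\fq$ to $\Irr$. The function $j\mapsto\dim\fq_j$ has both $1$ and $k$ as periods, so $\sum_{-k\le j<0}\dim\fq_j=k\dim\fq$. Hence $c$ is the same for $H$ and for $H^\Gamma$, and the induction hypothesis applies.

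\subsubsection{Nilpotent leading term}
Suppose $A_{-k}$ is regular nilpotent. In this paragraph, $\{e,2\crho,f\}$ denotes a principal triple of $\fh$ with $f=A_{-k}$, $\crho\in\fh_0$ and $e\in\fh_k$. It exists by the graded Jacobson--Morozov theorem. Choose a homogeneous basis $p_i$ of $\fh^e$ with $[\crho,p_i]=(d_i-1)p_i$. The vectors $p_{i,w}=(\ad f)^{d_i-1-w}p_i$, for $|w|<d_i$, form a basis of $\fh$, and $p_{i,w}$ has $\crho$-weight $w$. Put
\[
\cE=\{(i,\epsilon)\mid\epsilon\in\bQ,\ p_{i,0}\in\fh_\epsilon\}.
\]
Then the elements $t^{\epsilon+wk}p_{i,w}$, with $(i,\epsilon)\in\cE$ and $|w|<d_i$, form a topological basis of $L$. By Lemma \ref{l:slice} we may assume
\[
A_R=t^{-k}f+\sum_{(i,\epsilon)\in\cE,\ \epsilon\ge-d_ik}v_{i,\epsilon}\,t^{\epsilon+(d_i-1)k}p_i,
\qquad v_{i,\epsilon}\in\fm\ \text{ if }\epsilon=-d_ik .
\]

Let $k'\ge0$ be minimal such that $v_{i,\epsilon}\in\fm$ whenever $\epsilon<-d_ik'$. It is rational, and $k'<k$. We divide $R$ by these coefficients. Their number is
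\[
b=\#\{(i,\epsilon)\in\cE\mid -d_ik\le\epsilon<-d_ik'\}.
\]
Now apply the gauge transformation $t^{(k'-k)\crho}$. It identifies $L$ and $\cH$ with the corresponding objects $L'$ and $\cH'$ for $\theta'=\theta\circ\Ad\exp(2\pi\sqrt{-1}(k'-k)\crho)$. It preserves $h^0$ and $\Irr$, and it carries $A_R$ to
\[
A'_R=t^{-k'}f+(k-k')\crho+\sum_{\epsilon\ge-d_ik'}v_{i,\epsilon}\,t^{\epsilon+(d_i-1)k'}p_i\ \in\ L'_{\ge-k'}(R).
\]
The leading coefficient $A'_{-k'}$ is the sum of $f$ and terms of nonnegative $\crho$-weight, so it is regular \cite{Ko}. If $k'>0$, it lies in $f+\fh^e$ and differs from $f$, so it is not nilpotent \cite{Ko}. Thus \S\ref{ss:k=0} or \S\ref{sss:Levi} applies to $A'_R$. It remains to check that
\begin{equation}\label{eq:shear}
c(A,k)=c(A',k')+b.
\end{equation}

The basis vector $t^{\epsilon+wk}p_{i,w}$ is counted in the first sum of \eqref{eq:c} when $-(w+1)k\le\epsilon<-wk$. As $w$ varies, these intervals partition $[-d_ik,(d_i-1)k)$. The space $\fz=\fh^f$ is spanned by the $p_{i,1-d_i}$, so the second sum counts the pairs with $(d_i-1)k\le\epsilon\le d_ik$. The two sums therefore add up to
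\[
\#\{(i,\epsilon)\in\cE\mid|\epsilon|\le d_ik\}.
\]
The same formula holds for $(A',k')$, with $k'$ in place of $k$ and the same set $\cE$. Indeed, the associated graded of the centralizer of $A'_{-k'}$, for the $\theta'$-stable filtration by $\crho$-weights, is $\fh^f$. Hence
\[
2c(A,k)-2c(A',k')=\#\{(i,\epsilon)\in\cE\mid d_ik'<|\epsilon|\le d_ik\}.
\]
The Killing form is $\theta$-invariant, and it is nondegenerate on the zero weight space of each $\mathfrak{sl}_2$-isotypic component of $\fh$. So for each value of $d_i$, the numbers $\epsilon$ and $-\epsilon$ occur equally often. The right side is thus $2b$. This proves \eqref{eq:shear} and Proposition \ref{p:graded}. \qed

\section{Global deformations with fixed formal types}\label{s:global}
Let $\sigma=\td+A$ be a connection on $U$. A lift $A_R\in\fg\otimes\Omega(U)\otimes R$ of $A$ is \emph{locally trivial} if for each $s\in S$ we have $A_R=g_s\cdot A$ with $g_s\in G(R\lp{t_s})$. The reduction of $g_s$ fixes $A$, so we may assume $g_s\equiv1$ modulo $\fm$.

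\begin{lem}\label{l:trivialize}
Let $A_R$ be locally trivial. There are a quotient $R'$ of $R$ by $\dim\sH$ elements and $h\in G(\cO(U)\otimes R')$, congruent to $1$ modulo $\fm$, such that $A_{R'}=h\cdot A$. Here $\sigma$ need not be irreducible.
\end{lem}
\begin{proof}
Choose a complement $W$ to $\bK_U+\bK^\nabla$ in $\bK$. The kernel $W_0$ of $\nabla:W\to Q$ is isomorphic to $\sH$. Write $W=W_0\oplus W_1$. By successive approximation modulo powers of $\fm$, we factor $g=(g_s)$ as
\[
g=h\exp(w)\exp(a),\qquad h\in\exp(\bK_U\hot\fm),\quad w\in W\hot\fm,\quad a\in\bK^\nabla\otimes\fm .
\]
Let $R'$ be the quotient of $R$ by the coordinates of the $W_0$-component of $w$. We now work over $R'$.

As $\exp(a)$ fixes $A$, the form $\exp(w)\cdot A=h^{-1}\cdot A_{R'}$ is global modulo every $\fm^i$. Suppose $w\equiv0$ modulo $\fm^i$. By \eqref{eq:exp}, the image of $\nabla w$ in $Q\otimes\fm^i/\fm^{i+1}$ is zero. Since $\nabla:W_1\to Q$ is injective, $w\equiv0$ modulo $\fm^{i+1}$. Hence $w=0$ and $h=g\exp(-a)$.

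Regard $G$ as a closed subgroup of $\mathrm{SL}(\fg)$. The horizontal endomorphisms of $\fg\lp{t_s}$ form a finite-dimensional algebra, so the powers of $\ad\,a$ have uniformly bounded poles. Therefore the matrix entries of $h$ have bounded poles, and $h\in G(\cO(U)\otimes R')$ by (F2).
\end{proof}

\begin{lem}\label{l:versal}
Let $\sigma$ be irreducible, and let $w_1,\dots,w_{2\kappa}\in\bK$ represent a basis of $\sH$. Over $R=\bC\ps{y_1,\dots,y_{2\kappa}}$ there is a locally trivial lift $A_R=g_s\cdot A$ with $(g_s)\equiv\exp(\sum y_iw_i)$ modulo $\fm^2$.
\end{lem}
\begin{proof}
Take $n>\max(2g_X-2,0)$ such that $\Lambda=\bigoplus_st_s^{-n}\fg\ps{t_s}$ contains the $w_i$. We claim that $\nabla:\Lambda\to Q$ is surjective. Both spaces are linearly compact, so the image is closed. The continuous dual of $Q$ is $\bK_U$. If $\xi\in\bK_U$ annihilates the image, then $\nabla\xi\in\fg\otimes H^0(X,\Omega(-nS))=0$, so $\xi=0$. This proves the claim.

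Choose a basis $x_a$ of $\fg$ consisting of nilpotent elements. Write $\xi\in\Lambda\hot\fm$ as a finite sum $\sum_{j<0}\xi_{a,s,j}t_s^jx_a$ plus a regular part $\xi_+$. Fix an order of the factors and put
\[
E(\xi)=\prod\exp(\xi_{a,s,j}t_s^jx_a)\cdot\exp(\xi_+)\ \in\ \prod_sG(R\lp{t_s}).
\]
If $\eta\equiv0$ modulo $\fm^i$, then $E(\xi+\eta)\cdot A\equiv E(\xi)\cdot A-\nabla\eta$ modulo $\fm^{i+1}$. So by the claim we can correct $\sum y_iw_i$, by terms of order at least $2$, to an element $\xi$ such that $E(\xi)\cdot A$ is global modulo every $\fm^i$. By (F2) it is the required lift.
\end{proof}

\section{A space of global opers}\label{s:opers}
In this section $\sigma$ is irreducible, $\kappa=\kappa(\sigma)$, and $\beta$ is an oper structure on $\sigma$ with divisors $D_i$.

\begin{prop}\label{p:moves}
If $\ell(\beta)>\kappa$, there is a nonconstant algebraic family of oper structures on $\sigma$, over a smooth connected curve, whose divisors in $U$ have degrees $\deg D_i$.
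\end{prop}

\subsection{The space}
We first extend $(\sigma,\beta)$ to $X$. Near $s\in S$, choose a rational trivialization of the $B$-bundle in which the connection form lies in $(f+\fb\otimes\bC(X))\td t_s$, and apply $\crho(t_s)^n$. For large $n$ the form then lies in $t_s^{-n}(f+\fb\otimes\cO_{X,s})\td t_s$. So the $B$-bundle extends to $X$, the connection has poles bounded by $nS$, and $\phi_i$ gives an isomorphism $\cL_{\alpha_i}\simeq\Omega(nS-D_i)$. We take $n$ so large that these line bundles have degree greater than $\max(2g_X-2,0)$. Then $H^1(X,\cL_\alpha)=0$ for all positive roots $\alpha$, so the $B$-bundle is induced from a $T$-bundle.

For $D'=(D'_i)\in\prod_i\mathrm{Sym}^{\deg D_i}U$, let $E_{D'}$ be the $T$-bundle with $\cL_{\alpha_i}=\Omega(nS-D'_i)$. Let $\phi'_i$ be the canonical section of $\cL_{-\alpha_i}\otimes\Omega(nS)=\cO(D'_i)$. Let $\cT$ be the space of pairs consisting of $D'$ and a connection
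\[
\nabla_T+\sum_i\phi'_if_i+b
\]
on the induced $G$-bundle. Here $\nabla_T$ is a connection on $E_{D'}$ with poles bounded by $nS$, and $b\in H^0(X,\fn_{E_{D'}}\otimes\Omega(nS))$. Since $H^1(X,\fb_{E_{D'}}\otimes\Omega(nS))=0$, the space $\cT$ is an affine bundle over the space of divisors. Put $q=\dim H^0(X,\fn_{E_D})$. The Riemann--Roch theorem gives
\begin{equation}\label{eq:dimT}
\begin{split}
\dim\cT&=\ell(\beta)+r(g_X-1+n|S|)+q+(2g_X-2+n|S|)\dim N\\
&=\ell(\beta)+q+(g_X-1)\dim G+n|S|\dim B .
\end{split}
\end{equation}

Let $\tau_0\in\cT$ be the point given by $(\sigma,\beta)$. Let $\cT_0\subset\cT$ be the closed subset where $D'=D$ and where the canonical form, on a fixed small open subset of $U$, is that of $\tau_0$.

\begin{lem}\label{l:T0}
We have $\dim\cT_0\le q$.
\end{lem}
\begin{proof}
A point of $\cT_0$ is obtained from $\tau_0$ by a rational automorphism $\gamma$ of the $B$-bundle. The two connections have the same $\phi_i$ and $G$ is adjoint, so $\gamma$ is a section of $N_{E_D}$. It is regular on $U$, being a horizontal isomorphism between connections without poles. It is regular at $s\in S$ by the Drinfeld--Sokolov lemma for the derivation $t_s^n\partial_{t_s}$: use existence over $\bC\ps{t_s}$ and uniqueness over $\bC\lp{t_s}$. So $\cT_0$ is an orbit of the $q$-dimensional group $H^0(X,N_{E_D})$.
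\end{proof}

\subsection{Proof of Proposition \ref{p:moves}}
Let $R=\widehat{\cO}_{\cT,\tau_0}$. By (F1), the universal connection gives a lift $A_R$ of $A$. At each $s\in S$, the leading coefficient of $\tau_0$ lies in $f+\fb$ in a suitable local trivialization, so it is regular. We apply Proposition \ref{p:local} at the points of $S$ in turn. By \eqref{eq:dimT} and \eqref{eq:kappa}, the lift becomes locally trivial over a quotient of dimension at least
\[
\dim\cT-n|S|\dim B+\tfrac12\sum_s\delta_s=\ell(\beta)+q+\kappa .
\]
By Lemma \ref{l:trivialize}, it becomes isomorphic to $\sigma$ over a quotient $R'$ with
\[
\dim R'\ge\ell(\beta)+q-\kappa>q .
\]
We may take $R'$ to be a domain. Let $F$ be its fraction field. The universal $B$-reduction becomes a morphism $\beta_{R'}:U_{R'}\to G/B$ lifting $\beta$. Its generic fiber $\beta_F$ is an oper structure on $\sigma_F$ with divisors of degrees $\deg D_i$.

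The morphism $\beta_F$ extends to $X_F$, so it is an $F$-point of the scheme $\mathrm{Mor}(X,G/B)$, which is locally of finite type. Let $Z$ be the closure of its image. Suppose $Z$ is a point. Then $\beta_{R'}$ is the constant family $\beta$, so its divisors and its canonical form are those of $\beta$. Hence $\Spec R'\to\cT$ factors through $\cT_0$. As $R'$ is a quotient of $R$, Lemma \ref{l:T0} gives $\dim R'\le q$, a contradiction. So $\dim Z>0$. The properties of $\beta_F$ just listed hold on a dense open subset of $Z$, and we take a smooth connected curve in that subset. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}
\subsection{The upper bound}
Suppose $\ell(\beta)>\kappa$. We will find an oper structure with smaller $\wt$.

Take the family of Proposition \ref{p:moves}, and let $C$ be the smooth completion of its base. The family is a rational map from the smooth surface $C\times X$ to $G/B$, so it is defined outside a finite set $\Sigma$. For every $c\in C$, its restriction to $\{c\}\times U$ extends to a morphism $\beta_c:U\to G/B$. Transversality is a closed condition, so $\beta_c$ is transversal. Since $\sigma$ is irreducible, $\beta_c$ is an oper structure.

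The line bundles $\cL_\lambda$ and the sections $\phi_i$ of the family extend across $\Sigma$ to $C\times U$. The divisor $\cD_i$ of $\phi_i$ contains no fiber $\{c\}\times U$. So its closure $\overline{\cD}_i$ in $C\times X$ is finite and flat over $C$, of degree $\deg D_i$.

\begin{lem}
Some $\overline{\cD}_i$ meets $C\times S$.
\end{lem}
\begin{proof}
Suppose not. Then each component of $\overline{\cD}_i$ is a complete curve mapping to the affine curve $U$, so its image is a point. Hence there is a dense open $U_0\subset U$, with an \'etale coordinate, such that $C\times U_0$ avoids $\Sigma$ and all $\cD_i$. The coefficients of the canonical form are regular functions on $C\times U_0$. Since $C$ is complete, they do not depend on $c$. So all $\beta_c$ lie in one orbit of the finite group $\mathrm{Aut}(\sigma|_{U_0})$. This contradicts the fact that the family is nonconstant.
\end{proof}

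Choose $c$ such that some $\overline{\cD}_i$ meets $\{c\}\times S$. Consider the section $\Phi=\prod\phi_i^{n_i}$ of $\cL_{-2\rho}\otimes\Omega^{\sum n_i}$ on $C\times U$. All $n_i$ are positive, so the restriction of $\Phi$ to $\{c\}\times U$ has fewer than $\wt(\beta)$ zeros, counted with multiplicity.

It remains to account for the points of $\Sigma$. Outside $\Sigma$, the bundle $\cL_{2\rho}$ is the bundle of highest weight lines in $V_{2\rho}\otimes\cO$, where $V_{2\rho}$ is the irreducible representation of highest weight $2\rho$. The map $\cL_{2\rho}\to V_{2\rho}\otimes\cO$ extends across $\Sigma$. On $\{c\}\times U$ it factors through the subbundle $\cL_{2\rho}(\beta_c)$ defined by $\beta_c$. The dual map
\[
\cL_{-2\rho}(\beta_c)\to\cL_{-2\rho}|_{\{c\}\times U}
\]
sends $\prod\phi_i(\beta_c)^{n_i}$ to the restriction of $\Phi$. So the first of these sections has no more zeros than the second, and $\wt(\beta_c)<\wt(\beta)$. This proves (i).

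\subsection{A local isotropy lemma}
Let $F$ be a field containing $\bC$, and let $\partial,\partial'$ be $\bC$-linear derivations of $F$. They act on $F\lp{t}$ coefficientwise. Let $A_0\in\fg\lp{t}\td t$ have complex coefficients. For $g\in G(F\lp{t})$ we have $\partial(g\cdot A_0)=-\nabla_{g\cdot A_0}(\partial g\,g^{-1})$. Put
\[
\omega_g(\partial,\partial')=\Res\big(\partial g\,g^{-1},\ \nabla_{g\cdot A_0}(\partial'g\,g^{-1})\big).
\]

\begin{lem}\label{l:isotropic}
Suppose $g\cdot A_0\in f\psi+\fb\otimes F\lp{t}\td t$, where $\psi$ is a nonzero $1$-form killed by $\partial$ and $\partial'$. Then $\omega_g(\partial,\partial')=0$.
\end{lem}
\begin{proof}
Adjoining a root of $t$ multiplies the residue by a positive integer. Replacing $(g,A_0)$ by $(g\gamma^{-1},\gamma\cdot A_0)$, where $\gamma$ has complex coefficients, does not change it. So by the existence of canonical forms for formal connections \cite[\S9.5]{BV}, we may assume that $A_0$ has values in $\fb^-$.

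As in the theory of Miura opers \cite{FGa}, the element $g$ then lies in the big cell. To see this, write $g=u\dot wb$ with $u\in N(F\lp{t})$, $b\in B^-(F\lp{t})$ and $w$ in the Weyl group. The form $u^{-1}g\cdot A_0$ has values in $\Ad_{\dot w}\fb^-$, and all its $f_i$-components are nonzero. So $w=1$, and $g=ub$. Moreover $A_1=b\cdot A_0$ is the sum of $f\psi$ and a $\ft$-valued form.

Put $x=u^{-1}\partial u$ and $y=\partial b\,b^{-1}$, and define $x',y'$ in the same way from $\partial'$. With $\nabla=\nabla_{A_1}$ we have
\[
\omega_g(\partial,\partial')=\Res(x+y,\nabla x'+\nabla y').
\]
Here $x,x'$ have values in $\fn$, and $\nabla x'$ has values in $\fb$. The forms $\nabla y=-\partial A_1$ and $\nabla y'=-\partial'A_1$ have values in $\ft$. Since $(\fn,\fb)=0$ and $\Res(y,\nabla x')=-\Res(\nabla y,x')$, the only remaining term is $\Res(y,\nabla y')=\Res(y_\ft,\td y'_\ft)$. The $\ft$-components $y_\ft,y'_\ft$ are logarithmic derivatives, with respect to $\partial$ and $\partial'$, of an element of $T(F\lp{t})$. So they have no pole, and the residue is zero.
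\end{proof}

\subsection{Optimality}
\subsubsection{The generic deformation}
Take $R$, $A_R$ and $g_s$ from Lemma \ref{l:versal}. Let $F$ be an algebraic closure of the fraction field of $R$. Then $\widetilde\sigma=\td+A_R$ is a connection on $U_F$ with the formal types of $\sigma$. It is irreducible: since $G/P$ is proper, a horizontal reduction to a parabolic subgroup $P$ would specialize to one for $\sigma$ over the generic point of $X$.

The derivations $\partial/\partial y_i$ extend uniquely to $F$. Let $\cV$ be their span over $F$, of dimension $2\kappa$. Put $\omega=\sum_{s\in S}\omega_{g_s}$, an alternating form on $\cV$. Its matrix has entries in $R$ and reduces modulo $\fm$ to the matrix of \eqref{eq:pairing}. So $\omega$ is nondegenerate.

\subsubsection{An isotropic subspace}
Consider an oper structure on $\widetilde\sigma$, with apparent singularities $x_1,\dots,x_m\in U(F)$. For $\partial\in\cV$, the map $\varphi\mapsto\partial(\varphi(x_a))$ on $\cO(U)$ is a tangent vector at $x_a$. Let $\cV_0\subset\cV$ be the subspace where these $m$ vectors vanish. It has codimension at most $m$. We claim that $\omega$ vanishes on $\cV_0$.

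Fix a nonconstant $z\in\bC(X)$. Let $S'$ consist of $S$, the points $x_a$, and the zeros and poles of $\td z$. The canonical form gives a morphism $h:X_F-S'\to G$ with $h\cdot A_R=(f+v)\td z$. Each $p\in S'$ has a local coordinate $t_p$ killed by $\cV_0$. At $x_a$ we may take $\varphi-\varphi(x_a)$ for a suitable $\varphi\in\cO(U)$. So the action of $\cV_0$ on $F(X)$ agrees with its coefficientwise action on $F\lp{t_p}$.

For $p\in S'-S$, write $A_R=g_p\cdot0$ with $g_p\in G(F\ps{t_p})$. Then $\omega_{g_p}=0$, so $\omega=\sum_{p\in S'}\omega_{g_p}$ on $\cV_0$. Take $\partial,\partial'\in\cV_0$. Put $a_p=\partial g_p\,g_p^{-1}$ and $b=h^{-1}\partial h$, and define $a'_p,b'$ from $\partial'$. With $\nabla=\nabla_{A_R}$ we have
\[
\sum_{p\in S'}\omega_{hg_p}(\partial,\partial')=\sum_{p\in S'}\Res_p(a_p+b,\nabla a'_p+\nabla b').
\]
The sections $b$, $b'$, $\nabla a_p=-\partial A_R$ and $\nabla a'_p=-\partial'A_R$ are all regular on $X_F-S'$. By integration by parts and the residue theorem, the terms involving $b$ or $b'$ add up to zero. So the right side equals $\omega(\partial,\partial')$. The left side vanishes by Lemma \ref{l:isotropic}, which proves the claim.

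It follows that $2\kappa-m\le\dim\cV_0\le\kappa$, that is, $m\ge\kappa$.

\subsubsection{Return to complex coefficients}
Let $k_0\subset\bC$ be a countable algebraically closed field over which $X$, $S$, the $t_s$ and $A$ are defined. The field $F$ is algebraically closed and has the cardinality of $\bC$, so $F\simeq\bC$ over $k_0$. Such an isomorphism fixes $\sigma$ and carries $\widetilde\sigma$ to a connection $\sigma'$ with the properties in (ii). This completes the proof of Theorem \ref{t:main}. \qed

\section{Rigid connections and reducible connections}\label{s:applications}
\subsection{}
Recall that $\sigma$ is \emph{cohomologically rigid} if $H^1(X,j_{!*}\ad\,\sigma)=0$. Theorem \ref{t:main} and \eqref{eq:kappa} give the following.

\begin{cor}\label{c:rigid}
An irreducible cohomologically rigid $G$-connection on $U$ has an oper structure without apparent singularities. Conversely, let $\sigma$ be irreducible. If every irreducible connection with the formal types of $\sigma$ has such an oper structure, then $\sigma$ is cohomologically rigid.
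\end{cor}

This applies to all irreducible rigid connections among those studied in \cite{Ch,KS,JY}. It uses neither physical rigidity nor an automorphic counterpart of the connection.

\begin{cor}\label{c:scalar}
Let $\cM$ be an irreducible connection of rank $n$ on $U=\bP^1-S$, with $\infty\in S$ and arbitrary singularities. Put $\kappa=\frac12\dim H^1(\bP^1,j_{!*}\mathcal{E}nd\,\cM)$. There is $v\in\Gamma(U,\cM)$ such that $v,\nabla_{\partial_z}v,\dots,\nabla_{\partial_z}^{n-1}v$ is a basis outside at most $\kappa$ points of $U$. Thus $\cM$ is given by a monic differential operator of order $n$ with at most $\kappa$ singular points in $U$.
\end{cor}
\begin{proof}
Apply Theorem \ref{t:main} to the associated $\mathrm{PGL}_n$-connection. It has the same $\kappa$, because $H^1(\bP^1,\bC)=0$. We obtain a full flag $\cM_\bullet$ such that $\nabla_{\partial_z}$ induces isomorphisms $\cM_i/\cM_{i-1}\to\cM_{i+1}/\cM_i$ outside at most $\kappa$ points. The line bundle $\cM_1$ is trivial on $U$. Let $v$ be a generator.
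\end{proof}

\begin{cor}\label{c:complete}
Let $\sigma$ be an irreducible $G$-connection on the complete curve $X$, and let $x\in X$. Then $\sigma$ has an oper structure with at most $(g_X-1)\dim G$ apparent singularities other than $x$.
\end{cor}
\begin{proof}
Take $S=\{x\}$. Then $\delta_x=0$ in \eqref{eq:kappa}.
\end{proof}

\subsection{}
We now drop irreducibility.

\begin{thm}\label{t:reducible}
Every $G$-connection on $U$ has an oper structure. That is, it has a transversal reduction for which no $\phi_i$ is identically zero.
\end{thm}
\begin{proof}
By Theorem \ref{t:Arinkin}, after shrinking $U$ we may assume $A\in\fg^{(-1)}\otimes\Omega(U)$. We will deform $A$ inside $\fg^{(-1)}$, allowing a pole of large order $M$ at an extra point $x\in U$. Put $U'=U-\{x\}$ and $\fg_{-1}=\bigoplus\bC f_i$, and let $t$ be a coordinate at $x$.

Near $x$ we have $A=g\cdot0$ with $g\in G(\bC\ps{t})$ and $g(0)=1$. Factor $g=b_0u$ with $b_0\in B(\bC\ps{t})$ and $u\in N^-(\bC\ps{t})$. Then $A=b_0\cdot A_0$, where $A_0=u\cdot0$ has values in $\fn^-\cap\fg^{(-1)}=\fg_{-1}$.

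For $s\in S$, the space $\nabla(\fg\ps{t_s})$ is closed, and by Malgrange's index theorem \cite{Ma} it has finite codimension in a lattice. So there is $n\ge0$ such that it contains $t_s^n\fg\ps{t_s}\td t_s$ for all $s\in S$.

\emph{Step 1: a large family.} Put
\[
\Lambda_M=\fb\ps{t}\ \oplus\ t^{-M}\fg_{-1}\ps{t}\td t\ \oplus\ \bigoplus_{s\in S}t_s^n\fg^{(-1)}\ps{t_s}\td t_s .
\]
To $(\xi,\psi,\eta)\in\Lambda_M\hot\fm$ we attach the $\fg^{(-1)}$-valued local forms
\begin{equation}\label{eq:forms}
b_0\exp(\xi)\cdot(A_0+\psi)\ \text{ at }x,\qquad A+\eta_s\ \text{ at }s\in S .
\end{equation}
Let $Q'$ be defined like $Q$, with $\fg^{(-1)}$ and $U'$ in place of $\fg$ and $U$. We want the class of \eqref{eq:forms} in $Q'\hot\fm$ to vanish. Let $\Delta_M:\Lambda_M\to Q'$ be the linearization of this equation.

For $M=0$, the map $(\xi,\psi)\mapsto\Ad_{b_0}(\psi-\nabla_{A_0}\xi)$ is onto $\fg^{(-1)}\ps{t}\td t$ with finite-dimensional kernel. Indeed, the $\fb$-component of $\nabla_{A_0}\xi$ is given by a nonsingular first order system. As coherent cohomology on $X$ is finite-dimensional, $\Delta_0$ has finite-dimensional kernel and cokernel. Hence $\Delta_M$ has index $\mathrm{ind}\,\Delta_0+rM$.

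Let $R_0$ be the ring of formal functions on $\ker\Delta_M$. Choose a complement to the image of $\Delta_M$. By successive approximation, we correct the tautological element of $\Lambda_M\hot\fm$, by terms of order at least $2$, so that the class of \eqref{eq:forms} lies in this complement. Let $R$ be the quotient of $R_0$ by the coordinates of that class. Then $\dim R\ge\mathrm{ind}\,\Delta_0+rM$. By (F2), the forms \eqref{eq:forms} come from a lift $A_R\in\fg^{(-1)}\otimes\Omega(U')\otimes R$ of $A$.

\emph{Step 2: fixing the connection.} The lift $A_R$ is locally trivial at $s\in S$. Indeed, suppose $\eta_s\equiv0$ modulo $\fm^i$. By the choice of $n$, there is $\zeta\in\fg\ps{t_s}\otimes\fm^i$ such that $\nabla\zeta$ is divisible by $t_s^n$ and congruent to $\eta_s$ modulo $\fm^{i+1}$. By \eqref{eq:exp}, the form $\exp(\zeta)\cdot(A+\eta_s)-A$ is divisible by $t_s^n$ and vanishes modulo $\fm^{i+1}$. The iteration converges in $G(R\ps{t_s})$.

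At $x$, the form $A_0+\psi$ has values in $\fn^-$. Integrating one height at a time, we bring it by an element of $N^-(R\lp{t})$ to the form $\nu\frac{\td t}{t}$ with $\nu\in\fn^-\otimes\fm$. So $\dim N$ equations make $A_R$ locally trivial at $x$.

Now apply Lemma \ref{l:trivialize} on $U'$. We obtain a quotient domain $R'$ of $R$ and $h\in G(\cO(U')\otimes R')$ such that $A_{R'}=h\cdot A$ and $\dim R'\ge rM-c_0$. Here $c_0$ does not depend on $M$.

\emph{Step 3: non-degeneracy.} Suppose the $f_i$-component of $A_{R'}$ is zero. At $x$ it is a unit multiple of the $f_i$-component of $A_0+\psi$. So the $f_i$-component $\psi_i$ of $\psi$ vanishes over $R'$. The tangent space of $R'$ then lies in $\ker\Delta_M\cap\{\psi_i=0\}$. This space has dimension at most $\dim\ker\Delta_0+(r-1)M$. For large $M$ this contradicts $\dim R'\ge rM-c_0$.

Thus, for large $M$, the form $h\cdot A$ has values in $\fg^{(-1)}$ and all its $f_i$-components are nonzero. The element $h$ is defined over a finitely generated $\bC$-subalgebra of $R'$. Specializing at a general closed point of that subalgebra gives an oper structure on $\sigma$.
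\end{proof}

\end{document}
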